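\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs,float,algorithm}
\usepackage{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\PPA}{\ensuremath{\mathsf{PPA}}}
\newcommand{\PPAD}{\ensuremath{\mathsf{PPAD}}}
\newcommand{\Bez}[1]{\textnormal{\textsc{Real-B\'ezout}$_{#1}$}}
\newcommand{\Orth}[1]{\textnormal{\textsc{Orthogonal}$_{#1}$}}
\newcommand{\Tucker}{\textnormal{\textsc{Tucker}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}
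\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\He}{He}

\title{On the Complexity of B\'ezout's Theorem over the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $n$ real homogeneous polynomials of odd degree in more than $n$ variables have a common nonzero real root. This real form of B\'ezout's theorem is the algebraic counterpart of the Borsuk--Ulam theorem. For linear equations a root is found by Gaussian elimination. We determine the worst-case complexity of finding an approximate root in every higher odd degree.

First, we show that the problem is \PPA-complete, already for cubic trinomials and inverse-polynomial accuracy. Hardness persists with $n+n^{1-\gamma}$ variables for every fixed $\gamma>0$. In contrast, $O(n^3\log n)$ variables make every system of $n$ cubic forms tractable: a randomized algorithm finds an $\eps$-approximate root in expected time polynomial in the input length and $\log(1/\eps)$, with no assumption on conditioning.

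As an application, we classify the search problem of the Krein--Krasnosel'skii--Milman theorem, which asks for a vector in one subspace of $\ell_p^d$ orthogonal to another subspace of smaller dimension. It is linear algebra for $p=2$, and \PPA-complete for every other rational $p\ge1$ and for $p=\infty$.
\end{abstract}

\clearpage
\tablecontents
\clearpage

\section{Introduction}

\emph{Systems of polynomial equations} are a common currency of geometry, optimization, and numerical analysis. Deciding whether a system has a real solution is $\mathsf{NP}$-hard, even for quadratic forms~\citep{HL13}. There is, however, a classical situation in which nothing needs to be decided, because counting the variables already guarantees a solution.

Formally, let $f_1,\dots,f_n$ be real \emph{forms} (homogeneous polynomials) of odd degree in $N>n$ variables. Then there is a point $x\in\R^N$ with
\begin{equation}\label{eq:root}
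 f_1(x)=\dots=f_n(x)=0,\qquad x\ne0.
\end{equation}
Indeed, a generic system with $N=n+1$ has an odd number of complex projective roots by B\'ezout's theorem, and the nonreal ones come in conjugate pairs. The general case follows by compactness~\citep{Beh40}. The statement is also the special case of the Borsuk--Ulam theorem in which the odd map is a polynomial. This places it next to the class \PPA{} of search problems that are total by a parity argument~\citep{Pap94}.

Algorithms for such systems have mostly been studied on random inputs, following the 17th problem of \citet{Sma98}. Over the complex numbers, a root can be approximated in polynomial time on average~\citep{BP09,Lai17} and in the smoothed sense~\citep{BC11}. Over the reals, \citet{MS24} gave polynomial-time algorithms for random systems that are slightly underdetermined or have high degree. The worst case is much less understood. \citet{AGR24} introduced a class of total search problems based on the complex B\'ezout theorem, and noted that finding a root of $n$ forms in $n+1$ variables is an open problem. We address its real version.

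\begin{center}
\emph{How hard is it to find the real root that B\'ezout's theorem promises,\\ and does the task become easier with more variables?}
\end{center}

Known results on the Borsuk--Ulam theorem do not answer this question. They concern maps given by circuits with Boolean or $\max$ and $\min$ gates~\citep{ABB20,DFMS21}, or by piecewise-constant densities and point sets~\citep{FG18,FG19}. Polynomial approximation does derive the Borsuk--Ulam theorem from~\eqref{eq:root}, but it is not an efficient reduction, since both the degree and the dimension grow. To our knowledge, no hardness result was known for explicit forms of any fixed odd degree.

\subsection{Our results}

For a form $f$ of degree $D$, let $\norm f$ be the Frobenius norm of its symmetric coefficient tensor, so that $|f(x)|\le\norm f\,\norm x_2^D$. For a fixed odd $D$ we consider the following search problem.

\medskip\noindent\Bez{D}
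\begin{itemize}
\item \emph{Input:} Forms $f_1,\dots,f_n$ of degree $D$ in $N>n$ variables with $\norm{f_a}\le1$, given by their rational coefficients, and an accuracy $\eps\in(0,1)$ in binary.
\item \emph{Output:} A nonzero $x\in\Q^N$ with $|f_a(x)|\le\eps\norm x_2^D$ for every $a$.
\end{itemize}

Such a point is an \emph{$\eps$-root}. The case $D=1$ is linear algebra. Our main result classifies all other odd degrees.

\begin{theorem}[Abridged version of Theorem~\ref{thm:hard}]\label{thm:intro-hard}
For every odd $D\ge3$ there is a constant $c>0$ such that \Bez{D} is \PPA-complete for $N=n+1$ and $\eps=N^{-c}$. For $D=3$, this holds even if every form has at most three monomials.
\end{theorem}

The problem remains \PPA-complete with $n+n^{1-\gamma}$ variables, for any fixed $\gamma>0$. Additional variables can only help, since they may be set to zero. Our second result shows that, for cubic forms, polynomially many of them remove the difficulty altogether.

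\begin{theorem}[Abridged version of Theorem~\ref{thm:alg}]\label{thm:intro-alg}
There is a constant $C$ such that \Bez{3} with $N\ge Cn^3\log(2n)$ can be solved in expected time polynomial in the input length and $\log(1/\eps)$.
\end{theorem}

The required number of variables does not depend on $\eps$, and the system may be arbitrarily singular.

Theorem~\ref{thm:intro-hard} also determines the complexity of a theorem whose data are purely linear. A vector $x$ in a normed space is \emph{orthogonal} to a subspace $F$ if $\dist(x,F)=\norm x$. \citet{KKM48} deduced from the Borsuk--Ulam theorem that, for finite-dimensional subspaces with $\dim E>\dim F$, some nonzero $x\in E$ is orthogonal to $F$; see \citet{BV21} for a recent account. This fact is basic to perturbation theory~\citep{Kat66} and to lower bounds on widths~\citep{Pin85}.

\medskip\noindent\Orth{p}
\begin{itemize}
\item \emph{Input:} Rational bases of subspaces $E,F\subseteq\R^d$ with $\dim E>\dim F$, and $\eps\in(0,1)$.
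\item \emph{Output:} A nonzero rational $x\in E$ with $\dist_p(x,F)\ge(1-\eps)\norm x_p$.
\end{itemize}

\begin{theorem}[Abridged version of Theorem~\ref{thm:orth}]\label{thm:intro-orth}
For every fixed rational $p\ge1$ with $p\ne2$, and for $p=\infty$, \Orth{p} is \PPA-complete at inverse-polynomial accuracy.
\end{theorem}

For $p=2$, any nonzero vector in $E\cap F^\perp$ is an exact solution. Table~\ref{tab:results} collects the results.

\begin{table}[H]
\centering\small
\caption{Summary of results. The last row is elementary.}\label{tab:results}
\begin{tabular}{llll}
\toprule
\textbf{Problem}&\textbf{Regime}&\textbf{Complexity}&\textbf{Accuracy}\\
\midrule
\Bez{D}, odd $D\ge3$&$N=n+1$&\PPA-complete&Inverse polynomial\\
\Bez{D}, odd $D\ge3$&$N\ge n+n^{1-\gamma}$&\PPA-complete&Inverse polynomial\\
\Bez{3}&$N\ge Cn^3\log(2n)$&Expected polynomial time&Any $\eps>0$\\
\Orth{p}&$p\ne2$&\PPA-complete&Inverse polynomial\\
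\Orth{p}&$p=2$&Polynomial time&Exact\\
\bottomrule
\end{tabular}
\end{table}

\begin{remark}[Smoothed complexity]
\citet{BC11} solve complex systems perturbed by Gaussian noise of size $\sigma$ in expected time polynomial in the input size and $1/\sigma$. For a sufficiently small inverse-polynomial $\sigma$, such noise changes all values on the unit sphere by less than $N^{-c}/2$ with high probability. By Theorem~\ref{thm:intro-hard}, their result therefore has no analogue for real roots of cubic systems, unless all of \PPA{} is solvable in randomized polynomial time.
\end{remark}

\subsection{Technical overview}

\paragraph{Why the usual gate equations fail.}
To turn a circuit into polynomial equations, one normally introduces a variable for each gate and writes $w=uv$. Homogenizing gives $x_0^2w=x_0uv$, and every point with $x_0=0$ is then a spurious root. There is also a parity obstruction. The roots of a homogeneous system are invariant under negation, so an auxiliary variable determined by the inputs must be an odd function of them. Neither a constant nor a product of two odd functions is odd.

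\paragraph{Odd encodings of arbitrary values.}
We evaluate a circuit at two antipodal unit vectors $x$ and $-x$ at once. If a gate takes the values $b+a$ and $b-a$ there, we store the scalar $a$ and the \emph{vector} $bx$. Both are odd in $x$, and the gate rules become cubic equations in this encoding. Each new coordinate $w$ receives one equation $(\norm x^2+\delta w^2)w=P$, where every monomial of $P$ contains a coordinate of $x$. The small term $\delta w^3$ hardly affects the computation, but it forces $w=0$ when $x=0$. This removes the spurious roots.

\paragraph{Rescaling for underdetermined systems.}
If no direction carries much of the norm of a cubic system, then the system is nearly linear around a Gaussian point, and a Newton iteration finds a root. Otherwise we contract a heavy direction and try again. Each contraction reduces the Gram determinant of the forms. If the process runs for long, a comparison of two spectra shows that $j$ combinations of the forms are negligible on a subspace whose codimension is proportional to $j$. We discard these equations and recurse. Running longer improves the accuracy but costs no further dimensions.

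\paragraph{Cubic forms from non-Euclidean norms.}
For $1<p<\infty$, orthogonality in $\ell_p$ is expressed through $J_p(s)=\sgn(s)|s|^{p-1}$. The third Hermite coefficient of $J_p$ is a positive multiple of $p-2$. A Gaussian average of $J_p$ against a cubic Hermite polynomial therefore reproduces a prescribed cubic form on the sphere, exactly when $p\ne2$. For trinomials the average is five-dimensional, so a grid of polynomial size approximates it.

\subsection{Further related work}

\paragraph{\PPA-complete problems.}
\citet{ABB20} proved that Tucker's lemma is \PPA-complete. The first complete problems without a circuit in their input were consensus halving, necklace splitting, and the discrete ham sandwich problem~\citep{FG18,FG19}, and these are hard even at constant accuracy~\citep{DFHM22}. The ham sandwich problem is closely related to \Orth{1}, so the main content of Theorem~\ref{thm:intro-orth} is the range $1<p<\infty$. Over finite fields, \citet{GKSZ20} obtained complete problems from the Chevalley--Warning theorem. Our Lemma~\ref{lem:circuit} uses the sampling technique of \citet{DGP09} and \citet{CDT09}, which \citet{FHSZ20} applied to the same version of Tucker's lemma. The passage to $n+n^{1-\gamma}$ variables is the argument by disjoint copies that \citet{FHSZ20} use for additional cuts.

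\paragraph{Hardness from $\ell_p$ geometry.}
\citet{APY26} showed that affine variational inequalities on $\ell_p$ balls are \PPAD-complete for $p\ne2$ and tractable for $p=2$, and that quadratic ones are \PPAD-complete for $p=2$. We use two techniques that appear in their reductions. One is to define auxiliary variables implicitly, by low-degree equations that are monotone in those variables. The other is to shape the nonlinearity of an $\ell_p$ optimality condition into a prescribed gate by a weighted sum over a grid. Their gadgets use constant terms and an anchor coordinate of fixed sign, neither of which is available in a problem invariant under negation.

\paragraph{Forms in many variables.}
\citet{Bir57} proved that odd forms in sufficiently many variables have a common rational root. Polynomially many variables suffice, by \citet{Sch82} for cubics and \citet{LSZ25} for every fixed odd degree. These existence proofs separate systems of high rank from structured ones, and our algorithm uses a metric version of that distinction. Semistability of cubic systems has also been used for arithmetic purposes~\citep{Cub26}. Our regularity condition is a cubic analogue of the criterion of \citet{BR22} for real quadratic systems, and is related to the eigenregularity of \citet{DS14}. Rescaling with a determinant potential goes back to \citet{For02} and to tensor scaling~\citep{BGOWW18}. Additional degrees of freedom are also known to give efficient algorithms for quadratic equations in characteristic two~\citep{KPG99} and for consensus halving~\citep{AG21}.

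\section{Preliminaries}

\paragraph{Notation.}
We write $[m]=\{1,\dots,m\}$ and $e_i$ for the standard basis vectors. Without a subscript, $\norm\cdot$ is the Euclidean norm of a vector and the operator norm of a matrix. The Frobenius norm is $\norm\cdot_F$, and logarithms are natural. A cubic form is $f(x)=T(x,x,x)$ for a unique symmetric tensor $T$, and $\norm f=\norm T_F$. We use the corresponding inner product on cubic forms.

\subsection{Tucker's lemma and the class \texorpdfstring{\PPA}{PPA}}

A search problem is in \PPA{} if it reduces in polynomial time to finding a second leaf in a graph of maximum degree two that is described by a circuit and has a given leaf~\citep{Pap94}.

An instance of \Tucker{} is a Boolean circuit computing a labeling $\lambda:[m]^k\to\{\pm e_1,\dots,\pm e_k\}$. The labeling satisfies $\lambda((m+1)\mathbf 1-z)=-\lambda(z)$ for every \emph{boundary point} $z$, that is, every point with a coordinate in $\{1,m\}$. A solution is a pair $z,z'$ with $\norm{z-z'}_\infty\le1$ and $\lambda(z)=-\lambda(z')$. The dimension $k$ is part of the input.

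\begin{theorem}\label{thm:tucker}
\Tucker{} is in \PPA, with $m$ given in binary~\citep{FT81,Pap94,ABB20}. It is \PPA-hard for $m=8$~\citep{FG19,FHSZ20}.
\end{theorem}

\subsection{Noisy arithmetic circuits}

Our arithmetic circuits have three kinds of gates. An \emph{input gate} reads a coordinate of $u=(u_0,\dots,u_k)$. An \emph{affine gate} computes $c_0+\sum_{j\ge1}c_jh_j$ from earlier values $h_j$, with rational coefficients satisfying $\sum_{j\ge0}|c_j|\le2$. A \emph{product gate} multiplies two earlier values. An \emph{$\eta$-evaluation at $u$} assigns a real value to each gate, in such a way that every gate obeys its rule up to an additive error $\eta$.

\begin{lemma}\label{lem:circuit}
From a \Tucker{} instance on $[8]^k$ one can construct, in polynomial time, an arithmetic circuit with $k$ output gates such that the following hold for $\eta=10^{-5}k^{-3}$ and every unit vector $u\in\R^{k+1}$.
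\begin{enumerate}[label=(\roman*)]
\item All values in an $\eta$-evaluation at $u$ lie in $[-3,3]$.
\item Suppose that some $\eta$-evaluations at $u$ and $-u$ have output vectors $H^+$ and $H^-$ with $\norm{H^+-H^-}_1\le1$. Then a solution of the instance can be computed in polynomial time from any rational vector that is a positive multiple of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Samples.} Let $\Sigma=\{j/(40k^2):j\in\mathbb Z,\ |j|\le10k^2\}\subset[-1/4,1/4]$. For $s\in\Sigma$ define $z_s(u)\in[8]^k$ by
\[
 z_s(u)_i=1+\#\{j\in\{-3,\dots,3\}:8ku_i+s>j\},\qquad i\in[k].
\]
These points are pairwise at $\ell_\infty$-distance at most one. Call $s$ \emph{good} for $u$ if every $8ku_i+s$, $i\in[k]$, is at distance at least $1/(80k^2)$ from the integers. Each $i$ excludes at most one shift, so the fraction of bad shifts is at most $1/(20k)$. Let $\bar\lambda(u)$ be the average of $\lambda(z_s(u))$ over the good shifts.

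\emph{Comparisons.} Put $\theta=1/(100k)$ and $\psi(t)=(3t-t^3)/2$. The odd polynomial $\psi$ maps $[-2,2]$ into $[-1,1]$, and three gates compute it with error at most $3\eta$ when $|t|\le1.1$. Moreover,
\begin{equation}\label{eq:psi}
 \psi(t)\ge\tfrac{11}8t\quad(0\le t\le\tfrac12),\qquad 1-\psi(t)=\tfrac12(1-t)^2(2+t).
\end{equation}
For each $s,i,j$, the circuit computes $(8ku_i+s-j)/(16k)$ and applies $\psi$ to it repeatedly. All iterates lie in $[-1-\theta,1+\theta]$. If $s$ is good, the computed starting value has the correct sign and magnitude at least $1/(1280k^3)-2\eta\ge24\eta$. By~\eqref{eq:psi}, its magnitude grows by a factor of at least $5/4$ per iteration until it exceeds $1/2$. From then on, a distance $\Delta$ from the correct sign is replaced by at most $\frac58\Delta+3\eta$. After $O(\log(2k))$ iterations the value is within $\theta$ of $\sgn(8ku_i+s-j)$.

\emph{Boolean gates.} Represent true and false by $1$ and $-1$. We implement NAND by computing $(1-a-b-ab)/2$ and applying $\psi$. This bilinear function maps $[-1,1]^2$ into $[-1,1]$. Moving each argument by at most $\theta$ changes the computed value by at most $3\theta$, including the noise. Hence the output stays in $[-1-\theta,1+\theta]$. If both arguments are within $\theta$ of Boolean values, then by~\eqref{eq:psi} the output is within $2(3\theta)^2+3\eta\le\theta$ of their NAND.

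For each $s$ we feed the comparisons into a NAND circuit for $\lambda$. It produces values $b^+_{s,i}$ and $b^-_{s,i}$ for the statements $\lambda(z_s(u))=e_i$ and $\lambda(z_s(u))=-e_i$. An affine gate computes the average $\Lambda_i$ of $(b^+_{s,i}-b^-_{s,i})/2$ over $\Sigma$. The $i$th output gate multiplies $1+u_0$ by $\Lambda_i$. The bounds above give (i). Separating good and bad shifts, we obtain
\[
 \norm{\Lambda-\bar\lambda(u)}_1\le k\theta+\frac{k(1+\theta)+1}{20k}+k\eta\le0.12.
\]
The output vector $H$ therefore satisfies
\begin{equation}\label{eq:H}
 \norm{H-(1+u_0)\bar\lambda(u)}_1\le0.24+4k\eta\le\tfrac14.
\end{equation}

\emph{Decoding.} Replacing $u$ by $-u$ if necessary, assume $u_0\ge0$. Suppose that no two of the points $z_s(u)$ have opposite labels. Then $\norm{\bar\lambda(u)}_1=1$. Consider $Y=(1+u_0)\bar\lambda(u)-(1-u_0)\bar\lambda(-u)$.
\begin{itemize}
\item If $|u_i|\ge1/(2k)$ for some $i\in[k]$, then every $z_s(u)$ is a boundary point. A shift $s$ is good for $u$ exactly when $-s$ is good for $-u$, and in that case $z_{-s}(-u)=9\cdot\mathbf 1-z_s(u)$. Thus $\bar\lambda(-u)=-\bar\lambda(u)$ and $\norm Y_1=2$.
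\item Otherwise $u_0\ge\sqrt3/2$, and $\norm Y_1\ge(1+u_0)-(1-u_0)\ge\sqrt3$.
\end{itemize}
By~\eqref{eq:H}, $\norm{H^+-H^-}_1\ge\sqrt3-1/2>1$ in both cases. Under the hypothesis of (ii), two of the points $z_s(u)$ therefore form a solution. If $u=x/\norm x$ with $x$ rational, the comparisons defining these points can be decided exactly by checking signs and squaring.
\end{proof}

\section{Odd forms in few variables}

This section proves the main hardness result.

\begin{theorem}\label{thm:hard}
Fix an odd $D\ge3$ and $\gamma\in(0,1)$. There is $c>0$ such that \Bez{D} with $\eps=N^{-c}$ is \PPA-complete under each of the following restrictions:
\begin{enumerate}[label=(\roman*)]
\item $N=n+1$;
\item $N\ge n+n^{1-\gamma}$.
\end{enumerate}
For $D=3$, both statements hold for forms with at most three monomials.
\end{theorem}

\subsection{The construction}

Take the circuit and the value $\eta$ from Lemma~\ref{lem:circuit}, and let $\delta=\eta/(20000(k+1))$. The variables are a vector $x=(x_0,\dots,x_k)$ and, for every gate $v$, a scalar $a_v$ and a vector $y_v\in\R^{k+1}$. We write $z$ for the vector of all variables. To each gate we attach a cubic form $A_v$ and a quadratic form $B_v$. In the table, subscripts of $a$ and $y$ refer to the gates that feed $v$.
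\[
\begin{array}{lll}
\toprule
\text{Rule of }v&A_v&B_v\\
\midrule
u_i&\norm x^2x_i&0\\[2pt]
c_0+\sum_jc_jh_j&\norm x^2\sum_jc_ja_j&c_0\norm x^2+\sum_jc_j\ip x{y_j}\\[2pt]
h_1h_2&a_1\ip x{y_2}+a_2\ip x{y_1}&\ip{y_1}{y_2}+a_1a_2\\
\bottomrule
\end{array}
\]
The system consists of the cubic forms
\begin{align}
 &(\norm x^2+\delta a_v^2)\,a_v-A_v&&\text{for every gate }v,\label{eq:a}\\
 &(\norm x^2+\delta y_{v,i}^2)\,y_{v,i}-B_vx_i&&\text{for every gate $v$ and }0\le i\le k,\label{eq:y}\\
 &\norm x^2a_v&&\text{for every output gate }v.\label{eq:out}
\end{align}
There is one form for each auxiliary coordinate, and there are $k$ output forms against the $k+1$ coordinates of $x$. The number $N$ of variables thus exceeds the number of forms by exactly one. Each form in~\eqref{eq:a} and~\eqref{eq:y} has the shape $(\norm x^2+\delta w^2)w-P_w$ for an auxiliary coordinate $w$.

\subsection{Approximate roots}

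We first show that an approximate root cannot be concentrated on the auxiliary coordinates. Set $r=\delta N^{-3/2}/3$.

\begin{lemma}\label{lem:mass}
If $\norm z=1$ and all forms of the system have absolute value at most $\delta r^3$ at $z$, then $\norm x\ge r$.
\end{lemma}

\begin{proof}
The table gives $|A_v|\le2\norm x$ and $|B_v|\le2$, so $|P_w|\le2\norm x$ for every $w$. Some coordinate of $z$ has magnitude at least $N^{-1/2}$. If it belongs to $x$, we are done. If it is an auxiliary coordinate $w$, then
\[
 3r\le\delta|w|^3\le(\norm x^2+\delta w^2)|w|\le2\norm x+\delta r^3\le2\norm x+r.\qedhere
\]
\end{proof}

Dividing such a root by $\norm x$, we may assume that $\norm x=1$ and that all forms have absolute value at most $\delta$. The next lemma reads two evaluations of the circuit from it.

\begin{lemma}\label{lem:simulate}
Suppose that $\norm x=1$ and that the forms~\eqref{eq:a} and~\eqref{eq:y} have absolute value at most $\delta$ at $z$. Put $b_v=B_v(z)$ and $h_v^\pm=b_v\pm a_v$. Then $h^+$ is an $\eta$-evaluation at $x$, and $h^-$ is an $\eta$-evaluation at $-x$.
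\end{lemma}

\begin{proof}
Let $\rho=\eta/14$. We show by induction along the circuit that $h_v^+$ and $h_v^-$ obey the rule of $v$ up to $\eta$, and that $\norm{y_v-b_vx}\le\rho$.

Assume this for the gates preceding $v$. Their values extend to full $\eta$-evaluations by computing the remaining gates exactly. Lemma~\ref{lem:circuit}(i) then gives $|a_j|,|b_j|\le3$ for every earlier gate $j$. Consequently, for earlier gates $j$ and $j'$,
\[
 |\ip x{y_j}-b_j|\le\rho,\qquad|\ip{y_j}{y_{j'}}-b_jb_{j'}|\le6\rho+\rho^2\le7\rho.
\]
It follows that $B_v\pm A_v$ is within $13\rho$ of the value that the rule of $v$ prescribes for $h_v^\pm$. For an input gate it equals $\pm x_i$, and for an affine gate the error is at most $2\rho$. For a product gate we use the identity
\[
 (b_1\pm a_1)(b_2\pm a_2)=(b_1b_2+a_1a_2)\pm(a_1b_2+a_2b_1).
\]
The prescribed values are at most $9$ in magnitude, so $|A_v|,|B_v|\le10$.

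Let $w$ be $a_v$ or a coordinate of $y_v$. We have $|w+\delta w^3-P_w|\le\delta$ and $|P_w|\le10$. Hence $|w|\le11$ and $|w-P_w|\le(11^3+1)\delta=1332\delta$. Since $1332\delta\sqrt{k+1}\le\rho$, this gives $|a_v-A_v|\le\rho$ and $\norm{y_v-b_vx}\le\rho$. The total error in $h_v^\pm$ is at most $14\rho=\eta$.
\end{proof}

\subsection{From cubic forms to trinomials}

A \emph{basic trinomial} is a form $q_c(y)=y_1^3-y_2^3-c\,y_3y_4y_5$, where $c\in[-1,1]$ is rational and each $y_i$ is a variable or zero. Repetitions are allowed.

\begin{lemma}\label{lem:trinomial}
An instance of \Bez{3} can be transformed in polynomial time into a system of $nN^3$ basic trinomials in $nN^3+N-n$ variables with the following property. Every $\zeta$-root of the new system restricts to an $\eps$-root of the original one, where $\zeta=\eps/\poly(N)$.
\end{lemma}

\begin{proof}
Let $L=N^3$ and write $f_a=\sum_{j=1}^Lc_{a,j}\mu_j(x)$. Here $\mu_j$ ranges over the ordered products of three variables, and the $c_{a,j}\in[-1,1]$ are the tensor entries. Introduce variables $w_{a,1},\dots,w_{a,L-1}$, put $w_{a,0}=w_{a,L}=0$, and take the trinomials
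\[
 w_{a,j}^3-w_{a,j-1}^3-c_{a,j}\mu_j(x),\qquad a\in[n],\ j\in[L].
\]
Let $N'$ be the new number of variables and $\zeta=\eps/(2L^2N'^2)$. At a $\zeta$-root of unit norm, telescoping gives $|f_a(x)|\le L\zeta$ and $|w_{a,j}|^3\le L(\norm x^3+\zeta)$. Some coordinate has magnitude at least $N'^{-1/2}$, so $L(\norm x^3+\zeta)\ge N'^{-2}$. Thus $\norm x^3\ge1/(2LN'^2)$ and $|f_a(x)|\le\eps\norm x^3$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:hard}}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Membership is proved in Appendix~\ref{app:member}. For hardness, take a $\delta r^3$-root of the system \eqref{eq:a}--\eqref{eq:out} and normalize it as after Lemma~\ref{lem:mass}. By~\eqref{eq:out}, $|a_v|\le\delta$ at every output gate. The two evaluations of Lemma~\ref{lem:simulate} therefore have outputs at $\ell_1$-distance at most $2k\delta\le1$, and Lemma~\ref{lem:circuit}(ii) solves the \Tucker{} instance. Both $1/(\delta r^3)$ and the norms of the forms are polynomial in $N$. Dividing the forms by a common polynomial factor and applying Theorem~\ref{thm:tucker} proves (i) for $D=3$. Lemma~\ref{lem:trinomial}, followed by a division by $3$, gives the statement for trinomials.

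For (ii), take $J=n_0^{\lceil1/\gamma\rceil}$ copies of a hard system of $n_0$ forms in $n_0+1$ variables, on disjoint sets of variables. Then $n=Jn_0$ and $N-n=J\ge n^{1-\gamma}$. In an $\eps$-root of unit norm, some copy has norm at least $J^{-1/2}$, and it is a $J^{3/2}\eps$-root of the original system.

For $D>3$, multiply every cubic form by $\norm z^{D-3}$, which is a form because $D$ is odd. The values on the unit sphere do not change, and the norms remain polynomially bounded, so we can normalize again.
\end{proof}

\section{Cubic forms in many variables}

We now give the algorithm for underdetermined systems. We write $f=(f_1,\dots,f_n)$ for a system of cubic forms.

\begin{theorem}\label{thm:alg}
There are a constant $C$ and a randomized algorithm with the following guarantee. Given an instance of \Bez{3} with $N\ge Cn^3\log(2n)$, it returns an $\eps$-root in expected time polynomial in $N$, the bit length of the coefficients, and $\log(1/\eps)$.
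\end{theorem}

\subsection{Regular systems}

Suppose that $f_1,\dots,f_n$ are linearly independent. Let $\Gamma(f)$ be their Gram matrix, and let $S_1,\dots,S_n$ be the tensors of an orthonormal basis of their span. Define the positive semidefinite $N\times N$ matrix $M=M(f)$ by
\[
 v^{\mathsf T}Mv=\sum_{a=1}^n\norm{S_a(v,\cdot,\cdot)}_F^2.
\]
If $T_a$ is the tensor of $f_a$, the right side equals $\sum_{a,b}(\Gamma(f)^{-1})_{ab}\ip{T_a(v,\cdot,\cdot)}{T_b(v,\cdot,\cdot)}$. So $M$ is rational and independent of the basis. We call $f$ \emph{$\tau$-regular} if $\norm M\le\tau$. Since $\tr M=n$, this implies $N\ge n/\tau$.

\begin{lemma}\label{lem:regular}
There is an absolute constant $\nu_0>0$ with the following property. Suppose that $f$ is $\tau$-regular and $\nu:=n^2\tau\log(2nN)\le\nu_0$. Then a randomized algorithm, running in time polynomial in the input length and $b$, returns with probability at least $1/2$ a point within $2^{-b}$ of an exact root of norm at least one.
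\end{lemma}

\begin{proof}
All implied constants in this proof are absolute. Let $\ell_a=\sum_iS_a(e_i,e_i,\cdot)\in\R^N$, and let $\Pi$ be the orthogonal projection onto $\mathcal L=\operatorname{span}(\ell_1,\dots,\ell_n)$. Define
\[
 h_a(x)=S_a(x,x,x)-3\ip{\ell_a}x,\qquad\Psi(x)=(h(x),\Pi x)\in\R^n\times\mathcal L.
\]
Every zero of $\Psi$ is a zero of $f$. Draw a standard Gaussian vector $g\in\R^N$, and put $G_a=S_a(g,g,\cdot)-\ell_a$ and $H_a=S_a(g,\cdot,\cdot)$. Then
\begin{equation}\label{eq:taylor}
 h_a(g+v)=h_a(g)+3\ip{G_a}v+3v^{\mathsf T}H_av+S_a(v,v,v).
\end{equation}
Let $G$ be the $n\times N$ matrix with rows $G_a$, and let $H$ be the $nN\times N$ matrix obtained by stacking the $H_a$.

\emph{Moment bounds.} Wick's formula gives
\[
 \E\,h_a(g)^2=6,\qquad\E\,\ip{G_a}v\ip{G_b}v=2\ip{S_a(v,\cdot,\cdot)}{S_b(v,\cdot,\cdot)}.
\]
Since $\dim\mathcal L\le n$, it follows that
\begin{equation}\label{eq:moments}
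 \E\norm{\Psi(g)}^2\le7n,\qquad\E\,GG^{\mathsf T}=2I,\qquad\E\norm{G\Pi}_F^2=2\tr(\Pi M)\le2n\tau.
\end{equation}

Write $H=\sum_ig_iK_i$, where $K_iv=(S_a(e_i,v,\cdot))_{a\le n}$. We have $\sum_iK_i^{\mathsf T}K_i=M$. For $w=(w_1,\dots,w_n)\in\R^{nN}$ we also have
\[
 \sum_i\norm{K_i^{\mathsf T}w}^2=\Bigl\lVert\sum_aS_a(w_a,\cdot,\cdot)\Bigr\rVert_F^2\le\Bigl(\sqrt\tau\sum_a\norm{w_a}\Bigr)^2\le n\tau\norm w^2.
\]
A Gaussian series of $d_1\times d_2$ matrices satisfies $\Pr[\norm{\sum_ig_iK_i}\ge s]\le(d_1+d_2)e^{-s^2/(2\sigma^2)}$, where $\sigma^2$ is the larger of $\norm{\sum_iK_i^{\mathsf T}K_i}$ and $\norm{\sum_iK_iK_i^{\mathsf T}}$~\citep{Tro12}. Here $\sigma^2\le n\tau$, and integrating the tail bound yields
\begin{equation}\label{eq:Hbound}
 (\E\norm H^4)^{1/2}=O(n\tau\log(2nN))=O(\nu/n).
\end{equation}

The gradient of $\ip{G_a}{G_b}$ with respect to $g$ is $2H_aG_b+2H_bG_a$. The Gaussian Poincar\'e inequality $\operatorname{Var}\varphi\le\E\norm{\nabla\varphi}^2$ therefore gives
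\begin{equation}\label{eq:gram}
 \E\norm{GG^{\mathsf T}-2I}_F^2\le16\,\E\sum_b\norm{HG_b}^2\le16\,(\E\norm H^4)^{1/2}(\E\norm G_F^4)^{1/2}=O(\nu).
\end{equation}
In the last step we used $(\E\norm G_F^4)^{1/2}\le\sum_{a,i}(\E G_{a,i}^4)^{1/2}\le9\,\E\norm G_F^2=18n$, by hypercontractivity for quadratic polynomials.

Apply Markov's inequality to \eqref{eq:moments}--\eqref{eq:gram}. With probability at least $3/4$, for an absolute constant $C_0$,
\begin{equation}\label{eq:event}
 \norm{\Psi(g)}\le C_0\sqrt n,\qquad\norm H\le C_0\sqrt{\nu/n},\qquad\norm{GG^{\mathsf T}-2I}+\norm{G\Pi}\le C_0\sqrt\nu,
\end{equation}
and also $\sqrt N/2\le\norm g\le2\sqrt N$. For the last condition, note that $N/n\ge1/\tau$ is large when $\nu_0$ is small.

\emph{The iteration.} Assume these bounds. The derivative of $\Psi$ at $g$ is $Zv=(3Gv,\Pi v)$. The operator $ZZ^{\mathsf T}$ on $\R^n\times\mathcal L$ is within $O(\sqrt\nu)$ of $\operatorname{diag}(18I,I)$. For small $\nu_0$, the right inverse $Z^+=Z^{\mathsf T}(ZZ^{\mathsf T})^{-1}$ thus has norm at most $2$.

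Write $\Psi(g+v)=\Psi(g)+Zv+R(v)$, and let $\varrho=4C_0\sqrt n$. By~\eqref{eq:taylor}, the Lipschitz constant of $R$ on the ball $\norm v\le\varrho$ is at most
\[
 6\norm H\varrho+3\sqrt\tau\varrho^2=O(\sqrt\nu)\le\tfrac14.
\]
Hence $v\mapsto-Z^+(\Psi(g)+R(v))$ maps this ball into itself and is a $\frac12$-contraction. Its fixed point $v^*$ satisfies $\Psi(g+v^*)=0$, and $\norm{g+v^*}\ge\sqrt N/2-\varrho\ge1$. Starting from zero, $O(b+\log(2n))$ iterations approximate $v^*$ to the required accuracy.

\emph{Precision.} The quantities in~\eqref{eq:event} are $\poly(N)$-Lipschitz functions of $g$ for $\norm g\le3\sqrt N$, and the thresholds are at least $1/\poly(N)$. It therefore suffices to sample $g$ with $O(\log N)$ bits per coordinate, after increasing $C_0$. The projection $\Pi$ is rational, and the $S_a$ can be computed to any precision by exact Gram--Schmidt orthogonalization followed by normalization. Rounding errors do not accumulate, because the iteration is a contraction.
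\end{proof}

\subsection{Rescaling an irregular system}

Contracting a direction that violates regularity reduces the Gram determinant.

\begin{lemma}\label{lem:shrink}
Let $v$ be a unit vector with $v^{\mathsf T}M(f)v\ge\tau/2$, and let $P=I-vv^{\mathsf T}/2$. Then $\det\Gamma(f\circ P)\le e^{-3\tau/8}\det\Gamma(f)$.
\end{lemma}

\begin{proof}
The ratio of the two determinants is the Gram determinant of the tensors $S_a(P\cdot,P\cdot,P\cdot)$. Applying $P$ in the first argument reduces $\norm{S_a}_F^2=1$ by exactly $\frac34\norm{S_a(v,\cdot,\cdot)}_F^2$. Applying it in the other two arguments cannot increase the norm. By Hadamard's inequality, the ratio is at most
\[
 \prod_a\Bigl(1-\tfrac34\norm{S_a(v,\cdot,\cdot)}_F^2\Bigr)\le\exp\bigl(-\tfrac34v^{\mathsf T}Mv\bigr).\qedhere
\]
\end{proof}

A long sequence of contractions reveals equations that can be discarded.

\begin{lemma}\label{lem:drop}
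Let $r=32/\tau$ be an integer, $N>nr$, and $\sum_a\norm{f_a}^2\le1$. Let $U=P_1\cdots P_K$ result from $K$ successive applications of Lemma~\ref{lem:shrink}. Then there are $j\in[n]$, an orthogonal $n\times n$ matrix $Q$, and an $N\times(N-jr)$ matrix $V$ with orthonormal columns, such that for every $y$ the first $j$ coordinates of $Qf(Vy)$ have Euclidean norm at most
\[
 e^{-\tau K/(11n)}\norm y^3.
\]
\end{lemma}

\begin{proof}
We have $\norm U\le1$ and $\det U=2^{-K}$. Write the singular values of $U$ as $e^{-\beta_i}$ with $\beta_1\ge\dots\ge\beta_N\ge0$. Then $\sum_i\beta_i\le K$, and by monotonicity $\sum_{j=1}^n\beta_{jr}\le K/r=\tau K/32$.

Write the eigenvalues of $\Gamma(f\circ U)$ as $e^{-2\alpha_j}$ with $\alpha_1\ge\dots\ge\alpha_n$. Since $\det\Gamma(f)\le1$, Lemma~\ref{lem:shrink} gives $\sum_j\alpha_j\ge3\tau K/16$. Thus $\sum_j(\alpha_j-3\beta_{jr})\ge3\tau K/32$, and some $j$ satisfies
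\[
 \alpha_j-3\beta_{jr}\ge\frac{\tau K}{11n}.
\]
Let the rows of $Q$ be the eigenvectors of $\Gamma(f\circ U)$ in the above order. Let the columns of $V$ be the left singular vectors of $U$ with indices greater than $jr$. Then $Vy=Uw$ for some $w$ with $\norm w\le e^{\beta_{jr}}\norm y$. For every unit vector $\mu$ in the span of the first $j$ rows of $Q$,
\[
 |\ip\mu{f(Vy)}|\le\Bigl\lVert\sum_a\mu_a\,f_a\circ U\Bigr\rVert\,\norm w^3\le e^{-\alpha_j+3\beta_{jr}}\norm y^3.\qedhere
\]
\end{proof}

The loss of $jr$ dimensions does not depend on $K$. This is why the number of variables in Theorem~\ref{thm:alg} does not depend on $\eps$.

\subsection{Algorithm and proof of Theorem~\ref{thm:alg}}

Let $n_0$ be the original number of forms, and let $C_1$ be a sufficiently large integer constant. We fix
\[
 \tau=\frac1{C_1n_0^2\lceil\log_2(2n_0)\rceil},\qquad r=\frac{32}\tau,\qquad\xi=\frac\eps{C_1n_0},\qquad K=\frac{11n_0}\tau\Bigl\lceil\log_2\frac1\xi\Bigr\rceil.
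\]
Set all but $N_0=n_0r+1=O(n_0^3\log(2n_0))$ variables to zero. For large $C_1$ we have $n_0^2\tau\log(2n_0N_0)\le\nu_0$, so Lemma~\ref{lem:regular} applies to every $\tau$-regular system that occurs below. We may assume $\sum_a\norm{f_a}^2\le1$, by dividing the forms and $\eps$ by $n_0$ beforehand.

\begin{algorithm}[H]
\caption{A root of $n$ cubic forms in $N>nr$ variables}\label{alg:main}
\begin{enumerate}[leftmargin=2em,itemsep=3pt]
\item If $n=0$, return a unit vector. If the forms are linearly dependent, let $j=1$, let $Q$ be orthogonal with first row in $\ker\Gamma(f)$, let $V$ consist of $N-r$ columns of the identity, and go to Step~4.
\item Put $U=I$ and repeat the following $K$ times. Compute a rational $v\ne0$ whose Rayleigh quotient for $M(f\circ U)$ is within $\tau/2$ of the maximum.
\begin{enumerate}[label=(\alph*)]
\item If the quotient is at least $\tau/2$, replace $U$ by $U\bigl(I-vv^{\mathsf T}/(2\norm v^2)\bigr)$.
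\item Otherwise apply Lemma~\ref{lem:regular} to $f\circ U$ with accuracy $2^{-K}\xi$, and return the image of its output under $U$.
\end{enumerate}
\item Compute $j,Q,V$ as in Lemma~\ref{lem:drop}.
\item Recursively find a root $y$ of the last $n-j$ coordinates of $Qf(V\cdot)$, and return $Vy$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The recursion in Algorithm~\ref{alg:main} preserves the conditions $N>nr$ and $\sum_a\norm{f_a}^2\le1$, and it has depth at most $n_0$. We track the residual $\norm{f(x)}/\norm x^3$.

In Step~2(b), the system $f\circ U$ is $\tau$-regular. With probability at least $1/2$ we approximate an exact root $x^*$ of it with $\norm{x^*}\ge1$. As $\norm U\le1$ and $\norm{Ux^*}\ge2^{-K}$, the returned vector approximates the root $Ux^*$ of $f$ with relative error at most $\xi$. Its residual is $O(\xi)$. By Lemma~\ref{lem:drop} and the choice of $K$, every return from Step~4 increases the residual by at most $\xi$.

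It remains to control the bit lengths. The vectors $v$ need only $O(\log N_0)$ bits per coordinate, because $\norm M\le n_0$ and $\tau\ge1/N_0$. So within one call, $U$ and $f\circ U$ are rational of polynomial bit length. The positive definite matrices $UU^{\mathsf T}$ and $\Gamma(f\circ U)$ then have smallest eigenvalues at least $2^{-\poly}$. Step~3 does not need their exact eigenvectors. Any orthonormal bases that diagonalize them up to an error of one tenth of the smallest eigenvalue give the bound of Lemma~\ref{lem:drop} up to a constant factor. Such bases can be approximated to any precision in polynomial time, for example by Jacobi's method.

Before each recursive call we round $Q$, $V$, and the new coefficients to $O(\log(N_0/\xi))$ bits, and scale the new forms by $1-\xi$ to preserve the normalization. This prevents bit lengths from growing along the recursion, and changes the residual by $O(\xi)$ per level. The final residual is $O(n_0\xi)$, which is at most $\eps$ for large $C_1$.

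Step~2(b) is executed at most once, so a run succeeds with probability at least $1/2$. We check the output exactly, by comparing $f_a(x)^2$ with $\eps^2\norm x^6$, and repeat until it is a nonzero $\eps$-root.
\end{proof}

\section{Orthogonality in a non-Euclidean norm}

In this section we reduce systems of basic trinomials to \Orth{p}. Implied constants may depend on $p$.

\begin{theorem}\label{thm:orth}
Let $p\ge1$ be a fixed rational with $p\ne2$, or let $p=\infty$. There is $c_p>0$ such that \Orth{p} is \PPA-complete for $\eps=d^{-c_p}$, even when $\dim E=\dim F+1$.
\end{theorem}

\subsection{A Gaussian gadget}

Assume that $p<\infty$ and $p\ne2$. Let $g$ be a standard Gaussian vector in $\R^5$, let $m_p=\E|g_1|^p$, and recall the Hermite polynomial $\He_3(s)=s^3-3s$. To the trinomial $q_c$ we associate
\[
 P_c(g)=\He_3(g_1)-\He_3(g_2)-c\,g_3g_4g_5.
\]
The next lemma shows that $\ip gy$ can be nearly orthogonal to $P_c$ in $L_p$ only if $q_c(y)$ is small.

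\begin{lemma}\label{lem:gadget}
There is $\kappa>0$, depending only on $p$, such that for all $c\in[-1,1]$ and all nonzero $y\in\R^5$,
\[
 \min_{t\in\R}\ \E\,|\ip gy-tP_c(g)|^p\le\norm y^p\left(m_p-\kappa\Bigl(\frac{|q_c(y)|}{\norm y^3}\Bigr)^3\right).
\]
\end{lemma}

\begin{proof}
By homogeneity assume $\norm y=1$, so that $s=\ip gy$ is a standard Gaussian. For $\theta\in\R^5$,
\[
 \E\bigl[e^{\ip\theta g-\norm\theta^2/2}\bigm|s\bigr]=e^{s\ip\theta y-\ip\theta y^2/2}.
\]
Comparing the terms of degree three in $\theta$ gives $\E[P_c(g)\mid s]=q_c(y)\He_3(s)$. Let $J_p(s)=\sgn(s)|s|^{p-1}$. Since $m_{p+2}=(p+1)m_p$,
\begin{equation}\label{eq:hermite}
 \E[J_p(s)P_c(g)]=(m_{p+2}-3m_p)\,q_c(y)=(p-2)\,m_p\,q_c(y).
\end{equation}

For all real $r$ we have $|1-r|^p\le1-pr+O(|r|^{3/2}+|r|^{p+1/2})$, because the remainder is $O(r^2)$ near zero and $O(|r|^p)$ at infinity. Substituting $r=h/s$ and multiplying by $|s|^p$, we get for $s\ne0$
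\[
 |s-h|^p\le|s|^p-pJ_p(s)h+O\bigl(|h|^{3/2}|s|^{p-3/2}+|h|^{p+1/2}|s|^{-1/2}\bigr).
\]
Take $h=tP_c(g)$ with $|t|\le1$. Both $|s|^{p-3/2}$ and $|s|^{-1/2}$ have a finite moment of order $3/2$, and every moment of $P_c(g)$ is bounded uniformly in $c$. H\"older's inequality and~\eqref{eq:hermite} give
\[
 \E|s-tP_c(g)|^p\le m_p-p(p-2)m_p\,q_c(y)\,t+O(|t|^{3/2}).
\]
Choose $t=b\,\sgn((p-2)q_c(y))\,q_c(y)^2$ with a constant $0<b\le1/9$. Then $|t|\le1$, since $|q_c(y)|\le3$. The right side becomes $m_p-\bigl(p|p-2|m_pb-O(b^{3/2})\bigr)|q_c(y)|^3$, which proves the lemma for small $b$.
\end{proof}

\subsection{Discretization}

Let $\varphi_i=g_i$ for $i\le5$, $\varphi_6=\He_3(g_1)-\He_3(g_2)$, and $\varphi_7=g_3g_4g_5$, so that $P_c=\varphi_6-c\varphi_7$.

\begin{lemma}\label{lem:grid}
Given a rational $\xi\in(0,1)$, one can compute in time $\poly(1/\xi)$ vectors $\hat\varphi_1,\dots,\hat\varphi_7\in\Q^L$ such that, for all $\alpha\in\R^7$,
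\[
 \Bigl\lVert\sum_i\alpha_i\hat\varphi_i\Bigr\rVert_p=(1\pm O(\xi))\Bigl(\E\Bigl|\sum_i\alpha_i\varphi_i(g)\Bigr|^p\Bigr)^{1/p}.
\]
\end{lemma}

\begin{proof}
Let $R=\lceil1/\xi\rceil$ and divide $[-R,R]^5$ into $L=(2R^4)^5$ cubes of side $R^{-3}$. Replace each $\varphi_i$ by its value at the center on each small cube, and by zero outside $[-R,R]^5$. The gradients are $O(R^2)$ inside, and the Gaussian tails contribute $O(1/R)$ outside. So the error in $L_p$ is $O(\xi)$.

Multiplying the value on each cube by the $p$th root of its Gaussian measure maps these step functions isometrically into $\ell_p^L$. We compute each coordinate to within $\xi/L$. The total additive error for the combination with coefficients $\alpha$ is $O(\xi\norm\alpha)$. It is also a relative error $O(\xi)$, because the $\varphi_i$ are fixed and linearly independent.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:orth}}

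\begin{proof}[Proof of Theorem~\ref{thm:orth}]
Membership is proved in Appendix~\ref{app:member}. Let $p<\infty$. By Theorem~\ref{thm:hard} and Lemma~\ref{lem:trinomial}, it is \PPA-hard to find an inverse-polynomial approximate root of $n$ basic trinomials $q_{c_a}(y^a)$ in variables $z\in\R^{n+1}$. Here each entry of $y^a=y^a(z)\in\R^5$ is zero or a coordinate of $z$, and every coordinate of $z$ occurs in some $y^a$.

Apply Lemma~\ref{lem:grid} with a small $\xi$. In $\R^d=(\R^L)^n$, define
\[
 x(z)=\Bigl(\sum_{i=1}^5y^a_i(z)\,\hat\varphi_i\Bigr)_{a\le n},\qquad
 E=\{x(z):z\in\R^{n+1}\},\qquad
 F=\bigl\{(t_a(\hat\varphi_6-c_a\hat\varphi_7))_{a\le n}:t\in\R^n\bigr\}.
\]
The $\hat\varphi_i$ are linearly independent for small $\xi$, so $\dim E=n+1$ and $\dim F=n$.

Let $x(z)$ be a solution with accuracy $\eps\le\xi$. We recover $z$ by linear algebra, and normalize it to $\norm z=1$ for the analysis. The $p$th power of the distance to $F$ is a sum over the blocks, so Lemma~\ref{lem:grid} gives
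\[
 \sum_a\min_t\E|\ip g{y^a}-tP_{c_a}(g)|^p\ge(1-O(\xi))\,m_p\sum_a\norm{y^a}^p.
\]
Blocks with $y^a=0$ satisfy their equation exactly. For the others put $\rho_a=|q_{c_a}(y^a)|/\norm{y^a}^3\le3$. Since $\norm{y^a}\le\sqrt5$, Lemma~\ref{lem:gadget} implies $\norm{y^a}^p\rho_a^3=O(n\xi)$ for every $a$. One of the factors $\norm{y^a}^p$ and $\rho_a^3$ is thus $O(\sqrt{n\xi})$, and
\[
 |q_{c_a}(y^a)|=\norm{y^a}^3\rho_a=O\bigl((n\xi)^{3/(2p)}+(n\xi)^{1/6}\bigr).
\]
For a suitable $\xi=1/\poly(n)$, the vector $z$ solves the trinomial system to the required accuracy. As $n\le d\le\poly(n)$, this proves the theorem for finite $p$.

\emph{The endpoint $p=\infty$.} Given an instance $(E,F)$ of \Orth{1}, consider the instance $(F^\perp,E^\perp)$ of \Orth{\infty}, which has the same difference of dimensions. Let $y\in F^\perp$ be a solution. By duality,
\[
 (1-\eps)\norm y_\infty\le\dist_\infty(y,E^\perp)=\max\{\ip xy:x\in E,\ \norm x_1\le1\}.
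\]
Linear programming finds a maximizer $x$, and $\dist_1(x,F)\ge\ip xy/\norm y_\infty\ge(1-\eps)\norm x_1$.
\end{proof}

\section{Conclusions}

Finding the real root guaranteed by B\'ezout's theorem is \PPA-complete in every odd degree above one. The Borsuk--Ulam theorem thus has its full computational strength already for cubic trinomials, and for pairs of subspaces of $\ell_p^d$ with $p\ne2$. For cubic forms, the problem turns from hard to easy somewhere between $n+n^{1-\gamma}$ and $O(n^3\log n)$ variables.

We leave the location of this threshold open, as well as the existence of an algorithm with polynomially many variables for degree five and higher. Our hardness proof uses the positivity of $\norm x^2+\delta w^2$, and it says nothing about finding complex roots.

\begin{thebibliography}{99}\small
\bibitem[Aisenberg et al.(2020)]{ABB20} J.~Aisenberg, M.~L. Bonet, and S.~Buss. 2-D Tucker is PPA complete. \emph{J. Comput. Syst. Sci.}, 108:92--103, 2020.
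\bibitem[Aldi et al.(2024)]{AGR24} M.~Aldi, S.~Gharibian, and D.~Rudolph. An unholy trinity: TFNP, polynomial systems, and the quantum satisfiability problem. arXiv:2412.19623, 2024.
\bibitem[Alon and Graur(2021)]{AG21} N.~Alon and A.~Graur. Efficient splitting of necklaces. In \emph{ICALP}, 2021.
\bibitem[Anagnostides et al.(2026)]{APY26} I.~Anagnostides, I.~Panageas, and J.~Yan. On the role of geometry in solving variational inequalities. arXiv preprint, November 2026.
\bibitem[arXiv:2612.43720(2026)]{Cub26} Systems of cubic forms: Semistability, minimal models and local solubility. Preprint, arXiv:2612.43720.
\bibitem[Barvinok and Rudelson(2022)]{BR22} A.~Barvinok and M.~Rudelson. When a system of real quadratic equations has a solution. \emph{Adv. Math.}, 403, 2022.
\bibitem[Behrend(1940)]{Beh40} F.~Behrend. \"Uber Systeme reeller algebraischer Gleichungen. \emph{Compositio Math.}, 7:1--19, 1940.
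\bibitem[Beltr\'an and Pardo(2009)]{BP09} C.~Beltr\'an and L.~M. Pardo. Smale's 17th problem: Average polynomial time to compute affine and projective solutions. \emph{J. Amer. Math. Soc.}, 22, 2009.
\bibitem[Birch(1957)]{Bir57} B.~J. Birch. Homogeneous forms of odd degree in a large number of variables. \emph{Mathematika}, 4:102--105, 1957.
\bibitem[B\"urgisser and Cucker(2011)]{BC11} P.~B\"urgisser and F.~Cucker. On a problem posed by Steve Smale. \emph{Ann. of Math.}, 174, 2011.
\bibitem[B\"urgisser et al.(2018)]{BGOWW18} P.~B\"urgisser, A.~Garg, R.~Oliveira, M.~Walter, and A.~Wigderson. Alternating minimization, scaling algorithms, and the null-cone problem from invariant theory. In \emph{ITCS}, 2018.
\bibitem[Burshteyn and Volberg(2021)]{BV21} B.~Burshteyn and A.~Volberg. Orthogonality in normed spaces. arXiv:2107.02491, 2021.
\bibitem[Chen et al.(2009)]{CDT09} X.~Chen, X.~Deng, and S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. \emph{J. ACM}, 56(3), 2009.
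\bibitem[Daskalakis et al.(2009)]{DGP09} C.~Daskalakis, P.~W. Goldberg, and C.~H. Papadimitriou. The complexity of computing a Nash equilibrium. \emph{SIAM J. Comput.}, 39(1), 2009.
\bibitem[De and Servedio(2014)]{DS14} A.~De and R.~A. Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. In \emph{STOC}, 2014.
\bibitem[Deligkas et al.(2021)]{DFMS21} A.~Deligkas, J.~Fearnley, T.~Melissourgos, and P.~G. Spirakis. Computing exact solutions of consensus halving and the Borsuk--Ulam theorem. \emph{J. Comput. Syst. Sci.}, 117, 2021.
\bibitem[Deligkas et al.(2022)]{DFHM22} A.~Deligkas, J.~Fearnley, A.~Hollender, and T.~Melissourgos. Constant inapproximability for PPA. In \emph{STOC}, 2022.
\bibitem[Filos-Ratsikas and Goldberg(2018)]{FG18} A.~Filos-Ratsikas and P.~W. Goldberg. Consensus halving is PPA-complete. In \emph{STOC}, 2018.
\bibitem[Filos-Ratsikas and Goldberg(2019)]{FG19} A.~Filos-Ratsikas and P.~W. Goldberg. The complexity of splitting necklaces and bisecting ham sandwiches. In \emph{STOC}, 2019.
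\bibitem[Filos-Ratsikas et al.(2020)]{FHSZ20} A.~Filos-Ratsikas, A.~Hollender, K.~Sotiraki, and M.~Zampetakis. Consensus-halving: Does it ever get easier? In \emph{EC}, 2020.
\bibitem[Forster(2002)]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.}, 65, 2002.
\bibitem[Freund and Todd(1981)]{FT81} R.~M. Freund and M.~J. Todd. A constructive proof of Tucker's combinatorial lemma. \emph{J. Combin. Theory Ser. A}, 30, 1981.
\bibitem[G\"o\"os et al.(2020)]{GKSZ20} M.~G\"o\"os, P.~Kamath, K.~Sotiraki, and M.~Zampetakis. On the complexity of modulo-$q$ arguments and the Chevalley--Warning theorem. In \emph{CCC}, 2020.
\bibitem[Gr\"otschel et al.(1993)]{GLS93} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1993.
\bibitem[Hillar and Lim(2013)]{HL13} C.~J. Hillar and L.-H. Lim. Most tensor problems are NP-hard. \emph{J. ACM}, 60(6), 2013.
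\bibitem[Kato(1966)]{Kat66} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.
\bibitem[Kipnis et al.(1999)]{KPG99} A.~Kipnis, J.~Patarin, and L.~Goubin. Unbalanced oil and vinegar signature schemes. In \emph{EUROCRYPT}, 1999.
\bibitem[Krein et al.(1948)]{KKM48} M.~G. Krein, M.~A. Krasnosel'skii, and D.~P. Milman. On the defect numbers of linear operators in Banach space and on some geometric questions. \emph{Sbornik Trudov Inst. Mat. Akad. Nauk Ukr. SSR}, 11, 1948.
\bibitem[Lairez(2017)]{Lai17} P.~Lairez. A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time. \emph{Found. Comput. Math.}, 17, 2017.
\bibitem[Lampert et al.(2025)]{LSZ25} A.~Lampert, A.~Snowden, and T.~Ziegler. Polynomial bounds for Birch's theorem. arXiv:2512.00697, 2025.
\bibitem[Montanari and Subag(2024)]{MS24} A.~Montanari and E.~Subag. On Smale's 17th problem over the reals. arXiv:2405.01735, 2024.
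\bibitem[Papadimitriou(1994)]{Pap94} C.~H. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. \emph{J. Comput. Syst. Sci.}, 48:498--532, 1994.
\bibitem[Pinkus(1985)]{Pin85} A.~Pinkus. \emph{$n$-Widths in Approximation Theory}. Springer, 1985.
\bibitem[Schmidt(1982)]{Sch82} W.~M. Schmidt. On cubic polynomials IV: Systems of rational equations. \emph{Monatsh. Math.}, 93, 1982.
\bibitem[Smale(1998)]{Sma98} S.~Smale. Mathematical problems for the next century. \emph{Math. Intelligencer}, 20(2), 1998.
\bibitem[Tropp(2012)]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.
\end{thebibliography}

\appendix
\section{Membership in \texorpdfstring{\PPA}{PPA}}\label{app:member}

We show that both search problems are in \PPA{} for every accuracy given in binary. We first record the standard reduction from the Borsuk--Ulam theorem to Tucker's lemma.

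\begin{lemma}\label{lem:BU}
Suppose that an instance specifies a rational $\xi>0$ and an odd map $\phi:[-1,1]^{n+1}\to\R^n$. Assume that $\phi$ can be evaluated to $b$ bits in time polynomial in the input length and $b$. Assume also that $\norm{\phi(x)-\phi(x')}\le L\norm{x-x'}^{1/2}$ for a given $L$ of polynomial bit length. Then finding a rational $x$ with $1/2\le\norm x_\infty\le1$ and $\norm{\phi(x)}_\infty\le\xi$ is in \PPA.
\end{lemma}

\begin{proof}
Let $\hat\phi$ be a computed approximation of $\phi$ with error at most $\xi/4$ in each coordinate. Then $\tilde\phi(x)=(\hat\phi(x)-\hat\phi(-x))/2$ is odd and has the same error bound. Identify $[m]^n$ with the uniform grid in $[-1,1]^n$, and map a grid point $u$ to $x=(u,1-\norm u_\infty)$. This map is odd on the boundary, and $\norm x_\infty\ge1/2$. Choose $m$, of polynomial bit length, so that $\phi$ changes by at most $\xi/4$ between adjacent grid points.

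Label $u$ by $\sgn(\tilde\phi_i(x))e_i$, where $i$ is the least index maximizing $|\tilde\phi_i(x)|$. If $\tilde\phi(x)=0$, use $\pm e_1$, with the sign of the first nonzero coordinate of $x$. This is a \Tucker{} instance. A solution gives adjacent points $x$ and $x'$ with labels $e_i$ and $-e_i$. Then
\[
 \norm{\tilde\phi(x)}_\infty=\tilde\phi_i(x)\le\tilde\phi_i(x)-\tilde\phi_i(x')\le3\xi/4,
\]
so $\norm{\phi(x)}_\infty\le\xi$. Theorem~\ref{thm:tucker} completes the proof.
\end{proof}

\paragraph{Odd forms.}
Set all but $n+1$ variables to zero, and apply Lemma~\ref{lem:BU} with $\phi=f$ and $\xi=2^{-D}\eps$.

\paragraph{Orthogonality.}
Let $n=\dim F$, which we may assume is positive. Let the columns of $A$ be $n+1$ independent vectors of $E$, and let the columns of $B$ be a basis of $F$. After multiplying these matrices by integers of polynomial bit length, we have $\norm{Ax}_p\ge2\norm x_\infty$ and $\norm{By}_p\ge\norm y$ for all $x$ and $y$. Let $R$ be an integer bounding both $\norm{Ax}_p$ and $\norm{By}_p$ on the respective cubes $\norm x_\infty\le1$ and $\norm y_\infty\le1$. Put $\mu=\eps/(8R^2)$ and
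\[
 \phi(x)=\operatorname*{arg\,min}_{y\in\R^n}\ \norm{Ax-By}_p+\mu\norm y^2.
\]
The minimizer is unique, so $\phi$ is odd. The objective at any $y$ exceeds its minimum by at least $\mu\norm{y-\phi(x)}^2$. Using this at $x$ with $y=\phi(x')$, and at $x'$ with $y=\phi(x)$, gives
\[
 \mu\norm{\phi(x)-\phi(x')}^2\le\norm{A(x-x')}_p.
\]
The same growth bound, together with $\norm{\phi(x)}^2\le R/\mu$, shows that the ellipsoid method evaluates $\phi$ to $b$ bits in polynomial time~\citep{GLS93}.

Apply Lemma~\ref{lem:BU} with $\xi=\eps/(2R)$, and let $x$ be the resulting point. A nearest point $By^*$ to $Ax$ satisfies $\norm{y^*}\le\norm{By^*}_p\le2R$. Since $\norm{Ax}_p\ge1$, we conclude that
\[
 \dist_p(Ax,F)\ge\norm{Ax-B\phi(x)}_p-4\mu R^2\ge\norm{Ax}_p-\eps\ge(1-\eps)\norm{Ax}_p.
\]
Thus $Ax$ solves \Orth{p}.

\end{document}
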